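\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\intr}{int}

\begin{document}

\title[Brunn--Minkowski inequality for minimal surfaces]{The Brunn--Minkowski inequality for free boundary minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W(K)$ be the min-max width of a convex body $K\subset\R^3$. When $K$ is smooth and positively curved, this is the least area of an embedded free boundary minimal surface in $K$. It is proved that $W(K+L)^{1/2}\ge W(K)^{1/2}+W(L)^{1/2}$ for all convex bodies. For smooth positively curved bodies, equality holds exactly when $K$ and $L$ contain homothetic surfaces of least area. Analogues of Minkowski's first inequality and of his uniqueness theorem follow, together with applications to polyhedra. It is also proved, in every dimension, that the least area of a hypersurface separating the antipodal points of a symmetric convex body satisfies the Brunn--Minkowski inequality.\\

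\noindent{\it Keywords}: minimal surface, free boundary, width, Brunn--Minkowski inequality, convex polyhedron\\
{\it MSC}\,: 53A10, 49Q05, 52A40
\end{abstract}

\maketitle

\section{Introduction}
The free boundary problem asks for a minimal surface in a convex body $K\subset\R^3$ which meets $\partial K$ orthogonally. For smooth strictly convex $K$, disks were found by Struwe \cite{St} and Gr\"uter--Jost \cite{GJ}, and annuli by Maximo--Nunes--Smith \cite{MNS}; see \cite{SSWZ,KS} for recent existence results and \cite{PZ} for the uniqueness of the embedded annulus in the ball. Wang \cite{W} showed that there is an embedded solution of least area, and that this area is the min-max width $W(K)$. These results deal with one body at a time. The subject of this paper is the way the solution depends on the body.

The question arises naturally for polyhedra. Suppose that $P=\{x:\langle x,\nu_i\rangle\le h_i\}$, with unit normals $\nu_i$, contains a free boundary minimal surface $\Sigma$ whose boundary has length $\ell_i$ on the $i$th face. Then
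\begin{equation}\label{balance}
\sum\ell_i\nu_i=0,\qquad\sum\ell_ih_i=2\,{\rm Area}(\Sigma),
\end{equation}
and the conjugate surface of $\Sigma$ is bounded by segments parallel to the $\nu_i$. In a tetrahedron the first equation determines the $\ell_i$ up to scale. Smyth \cite{Sm} used this fact to construct disks from solutions of the Plateau problem, and Choe \cite{C} used it to construct annuli from solutions of a periodic Plateau problem. (For a min-max approach to polyhedra see \cite{J}.) With more than four faces the method meets an obstacle, pointed out in \cite[Section 6]{C}: the surface may fit a different polyhedron with the same normals. One needs to know how the lengths $\ell_i$ are related to the support numbers $h_i$.

Now \eqref{balance} has the same form as the relations between the face areas, the support numbers and the volume of $P$. Those quantities are governed by the Brunn--Minkowski theory \cite{Sc}. We show that the free boundary minimal surfaces of least area have such a theory of their own. For all convex bodies $K,L\subset\R^3$ we prove
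\begin{equation}\label{BM}
W(K+L)^{1/2}\ge W(K)^{1/2}+W(L)^{1/2}.
\end{equation}
For smooth positively curved bodies, equality holds if and only if a least area surface of $K$ is homothetic to one of $L$ (Theorem \ref{main}). The topology of the surfaces is not restricted. Furthermore, if $\Sigma$ is a least area surface in any such body, with outward conormal $\nu$, then for every convex body $L$ with support function $h_L$,
\begin{equation}\label{M1}
\int_{\partial\Sigma}h_L(\nu)\ge2\sqrt{W(L)\,{\rm Area}(\Sigma)},
\end{equation}
and the constant is optimal for each $L$ (Theorem \ref{mink}). It follows that $\Sigma$ is determined up to translation by the distribution of its conormals (Corollary \ref{unique}). For polyhedra with given normals, $W^{1/2}$ is a concave function of the $h_i$, and lengths $\ell_i$ satisfying \eqref{balance} form the gradient of $W$ (Corollary \ref{poly}). These statements concern the solution of least area; they do not decide Choe's question of which pyramids contain an annulus.

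There is a companion result in all dimensions. For a convex body $K=-K$ in $\R^{n+1}$ let $I(K)$ be the least area of a hypersurface which cuts $K$ into two parts interchanged by $x\mapsto-x$. We prove that
$$I(K+L)^{1/n}\ge I(K)^{1/n}+I(L)^{1/n}$$
for every $n\ge1$ (Theorem \ref{sym}). The minimizing hypersurfaces may be singular.

To our knowledge the closest precedent for \eqref{BM} is the inequality of Artstein-Avidan and Ostrover \cite{AO} for the least action of a closed characteristic on a convex hypersurface. For other estimates on widths and waists of convex bodies see \cite{AHK}. Inequalities of the type \eqref{M1} for arbitrary minimal surfaces were obtained by Brendle \cite{B} when $L$ is a ball, and by Du--Yi--Zhao \cite{DYZ} for symmetric $L$, with a constant which is sharp for ellipsoids and certain long bodies.

We bound the second derivative of $W$ by means of a barrier, as Bavard and Pansu \cite{BP} did for the isoperimetric profile. The barrier is made from the solution of a Neumann problem, following the proof of the classical inequality by Kolesnikov and Milman \cite{KM}. Their proof needs nonnegative Ricci curvature, and on a minimal surface the curvature has the opposite sign. The main point of this paper is that the stability which a least area surface retains is enough to absorb the curvature term. In Section 3 we see this by applying the stability inequality to the two Hodge potentials of the variation of the normal. In Section 5 we use instead test functions of the kind introduced by Ros \cite{R} and Savo \cite{Sa}.

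\section{Width of a convex body}
A {\it convex body} is a compact convex set with nonempty interior. We call it {\it regular} if its boundary is smooth and has positive definite second fundamental form $\II$. Every convex body is a Hausdorff limit of regular ones. The outward unit normal of $\partial K$ is denoted by $\nu$, and support functions are positively homogeneous of degree one. If $K$ is regular and $g$ is smooth away from $0$ and positively homogeneous of degree one, then for small $|t|$ there is a regular body $K_t$ with
$$h_{K_t}=h_K+tg.$$
If $x\in\partial K$ has normal $\nu$, the point of $\partial K_t$ with the same normal is $x+tDg(\nu)$. Note that $\langle Dg(\nu),\nu\rangle=g(\nu)$.

\begin{definition}
A {\it sweepout} of a convex body $K\subset\R^3$ is an $L^1$-continuous path of sets $E_s\subset K$ of finite perimeter, from $\emptyset$ to $K$, such that the perimeter ${\rm Per}(E_s;B_r(p)\cap\intr K)$ tends to $0$ as $r\to0$, uniformly in $s$ and $p$. The {\it width} of $K$ is
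$$W(K)=\inf_{\{E_s\}}\,\sup_s\,{\rm Per}(E_s;\intr K).$$
\end{definition}

The width is positive by the relative isoperimetric inequality. It is invariant under isometries, homogeneous of degree two, and monotone under inclusion, because sweepouts can be restricted. Therefore it is continuous in the Hausdorff metric.

In Sections 2--4 a {\it free boundary minimal surface} $\Sigma$ in a regular body $K$ is a smooth, compact, connected, properly embedded minimal surface orthogonal to $\partial K$. Thus $\nu$ is its outward conormal. We write $|\Sigma|$ for its area and $x$ for its position vector. The divergence theorem gives
\begin{equation}\label{flux}
\int_{\partial\Sigma}\nu=0,\qquad\int_{\partial\Sigma}h_K(\nu)=\int_{\partial\Sigma}\langle x,\nu\rangle=2|\Sigma|.
\end{equation}
The following is all we need from min-max theory.

\begin{theorem}[\cite{LZ,GLWZ}; see also \cite{W}]\label{minmax}
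Every regular body $K\subset\R^3$ contains a free boundary minimal surface of area at most $W(K)$.
\end{theorem}

Indeed, the boundaries of the sets $E_s$ form a $1$-sweepout in the sense of \cite{LMN}, so $W(K)$ is at least the first width defined there. By \cite{GLWZ} the latter is a sum, with positive integer coefficients, of areas of free boundary minimal surfaces. They are properly embedded by the maximum principle.

Next we fix notation for the second variation, in any dimension. Let $\Sigma^n\subset\R^{n+1}$ be a minimal hypersurface with unit normal $N$ and shape operator $A=-dN$. For $V:\Sigma\to\R^{n+1}$ write $dV(e)=Be+\langle Y,e\rangle N$, where $Be$ and $Y$ are tangent to $\Sigma$. If $V=X+\varphi N$ with $X$ tangent, then
\begin{equation}\label{BY}
B=\nabla X-\varphi A,\qquad Y=\nabla\varphi+AX.
\end{equation}
The area of the map $x+V$ is
\begin{equation}\label{area}
|\Sigma|+\int_\Sigma\tr B+\frac12Q(V)+O(\|V\|_{C^1}^3),\qquad Q(V):=\int_\Sigma|Y|^2+(\tr B)^2-\tr(B^2).
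\end{equation}
We use the same letter for a quadratic form and its polarization. From \eqref{BY},
\begin{equation}\label{special}
\begin{gathered}
Q(\varphi N)=q(\varphi):=\int_\Sigma|\nabla\varphi|^2-|A|^2\varphi^2,\qquad Q(\varphi N,N)=-\int_\Sigma|A|^2\varphi,\\
Q(x,V)=(n-1)\int_\Sigma\tr B.
\end{gathered}
\end{equation}

We now sweep out $K$ by the surfaces parallel to $\Sigma$, as Zhou \cite{Z} did in closed manifolds, and carry them over to $K_t$.

\begin{proposition}\label{barrier}
Let $\Sigma$ be a free boundary minimal surface in a regular body $K\subset\R^3$, and put $\xi=Dg(\nu)$ on $\partial\Sigma$. Let $V:\Sigma\to\R^3$ be smooth with $\langle V,\nu\rangle=g(\nu)$ on $\partial\Sigma$. Then, for small $|t|$,
$$W(K_t)\le|\Sigma|+t\int_{\partial\Sigma}g(\nu)+\frac M2t^2+O(|t|^3),$$
where
$$M=\max_{\sigma\in\R}\Big\{Q(V+\sigma N)-\int_{\partial\Sigma}\II(V+\sigma N-\xi,V+\sigma N-\xi)\Big\}.$$
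\end{proposition}

\begin{proof}
$\Sigma$ divides $K$ into two parts. Let $d:K\to\R$ be the signed distance to $\Sigma$, positive on the side of $N$. Let $z\in K\setminus\Sigma$, $s=d(z)$, and let $y\in\Sigma$ be a point nearest to $z$. If $y$ were on $\partial\Sigma$ we would have $\langle z-y,\nu(y)\rangle\ge0$, against strict convexity. So $y$ is an interior point, $z=y+sN(y)$, and $\Id-sA\ge0$ at $y$. As $\tr A=0$, we have $0\le\det(\Id-sA)\le1$ there. Given $s_0>0$, the points nearest to those $z$ with $|d(z)|\ge s_0$ form a compact subset of $\Sigma\setminus\partial\Sigma$. By the area formula there is $\delta>0$ such that
\begin{equation}\label{far}
\mathcal H^2(\{d=s\})\le|\Sigma|-\delta\qquad\text{for }|s|\ge s_0.
\end{equation}
For small $|s|$, extend $\Sigma$ slightly across its boundary and let $\Sigma_s\supset\{d=s\}$ be the part in $K$ of the parallel surface at distance $s$. Since $N$ is tangent to $\partial K$ along $\partial\Sigma$, the implicit function theorem gives a smooth family of parametrizations $F_s:\Sigma\to\Sigma_s$ with $F_s=x+sN+O(s^2)$ and $F_s(\partial\Sigma)\subset\partial K$.

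The sets $E_s=\{d<s\}$ form a sweepout. They are $L^1$-continuous since the level sets have zero volume, and area does not concentrate for small $|s|$. Suppose $|s|\ge s_0$ and $d(z)=d(z')=s$. With $y$ as above and $e=(z-y)/|s|$, the inequality $|z'-y|\ge|s|$ gives $\langle z'-z,e\rangle\ge-|z'-z|^2/2s_0$. Hence, in a ball of radius $s_0/4$, the points of $\{d=s\}$ for which $e$ is within $1/4$ of a fixed unit vector lie on a Lipschitz graph with a universal constant. So area does not concentrate for these $s$ either.

Let $Z$ be a smooth field on $\R^3$ equal to $Dg(\nu)$ on $\partial K$. Then $\Id+tZ$ maps $K$ diffeomorphically onto $K_t$ for small $|t|$. Along $\partial\Sigma$ the field $V-Z$ is tangent to $\partial K$, so it extends from $\Sigma$ to a field $T$ on $K$ tangent to $\partial K$. Put $\Phi_t=(\Id+tZ)\circ\exp(tT)$. Then $\Phi_t(E_s)$ is a sweepout of $K_t$. For small $s,t$ we have
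$$\Phi_t\circ F_s=x+sN+tV+R+O(|s|^3+|t|^3),$$
where the field $R$ is quadratic in $(s,t)$. On $\partial\Sigma$ this point lies on $\partial K_t$. So does $x+t\xi$, where the normal is $\nu$. Their difference is $w:=sN+t(V-\xi)$ to first order, and $w\perp\nu$. Hence $\langle R,\nu\rangle=-\frac12\II(w,w)$. By \eqref{area} and the divergence theorem, the area of $\Phi_t(\Sigma_s)$ is
$$|\Sigma|+t\int_{\partial\Sigma}g(\nu)+\frac12\Big(Q(sN+tV)-\int_{\partial\Sigma}\II(w,w)\Big)+O(|s|^3+|t|^3).$$
The quadratic form in parentheses equals $Mt^2-m(s-\sigma_0t)^2$, where $\sigma_0$ is the maximizing $\sigma$ and $m=\int_\Sigma|A|^2+\int_{\partial\Sigma}\II(N,N)>0$. Since $|s|^3\le4|s-\sigma_0t|^3+4|\sigma_0t|^3$, the desired bound holds for $|s|\le s_0$ once $s_0$ is fixed small enough. For $|s|\ge s_0$ the perimeter of $\Phi_t(E_s)$ is at most $(1+C|t|)(|\Sigma|-\delta)$ by \eqref{far}, and this is below the desired bound when $|t|$ is small.
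\end{proof}

Taking $t=0$ and using Theorem \ref{minmax}, we recover the fact \cite{W} that
$$W(K)=\min\{|\Sigma|:\Sigma\text{ is a free boundary minimal surface in }K\}$$
for regular $K$. A surface attaining this minimum will be called a {\it least area surface} of $K$.

\section{Least area surfaces}
How small can $M$ be made by a good choice of $V$? When $\Sigma$ is flat, the gradient of a harmonic function has $Q\le0$. In this section we find a substitute for it on a curved surface. Throughout, $\Sigma$ is a least area surface of a regular body $K\subset\R^3$. Call a function $\varphi$ {\it balanced} if $\int_\Sigma|A|^2\varphi=0$.

\begin{lemma}\label{stable}
Suppose $\Sigma$ is not flat.
\begin{itemize}
\item[(a)] If $\langle V,\nu\rangle=0$ on $\partial\Sigma$ and $Q(V,N)=0$, then $Q(V)\ge0$. Equality forces $V=0$ on $\partial\Sigma$.
\item[(b)] $q(\varphi)>0$ for every nonzero balanced $\varphi\in H^1(\Sigma)$.
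\item[(c)] $q(\psi)>0$ for every nonzero $\psi\in H^1_0(\Sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Proposition \ref{barrier} with $g=0$ gives $M\ge0$, that is,
$$Q(V)\ge\min_\sigma\Big\{\sigma^2\int_\Sigma|A|^2+\int_{\partial\Sigma}\II(V+\sigma N,V+\sigma N)\Big\}.$$
Both claims follow.

(b) By (a), \eqref{special} and density, $q\ge0$ on balanced functions. Suppose $\varphi$ is balanced and $q(\varphi)=0$. Then $\varphi$ is $q$-orthogonal to the balanced functions and also to the constants. So it is a smooth solution of $\Delta\varphi+|A|^2\varphi=0$ with $\partial_\nu\varphi=0$. By (a) it vanishes on $\partial\Sigma$, and unique continuation gives $\varphi\equiv0$.

(c) We adapt Filonov's comparison of Dirichlet and Neumann eigenvalues \cite{F}. Put $N_a=\langle N,a\rangle$. The map $a\mapsto N_a$ is injective because the Gauss image has interior points. The quadratic form $a\mapsto q(N_a)$ on $\R^3$ has trace $\int|dN|^2-|A|^2=0$, so it is nonpositive at two linearly independent vectors. Suppose $q(\psi)\le0$. We can then choose $a$ such that $q(N_a)\le0$ and $N_a,\psi$ are linearly independent. Since $\Delta N_a+|A|^2N_a=0$, we have $q(N_a,\psi)=0$. Thus $q\le0$ on the plane spanned by $N_a$ and $\psi$. This plane contains a nonzero balanced function, contradicting (b).
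\end{proof}

\begin{proposition}\label{key}
Let $f$ be a smooth function on $\partial\Sigma$ with $\int_{\partial\Sigma}f=0$. Then there is a smooth $V:\Sigma\to\R^3$ with $\langle V,\nu\rangle=f$ on $\partial\Sigma$ and $Q(V,N)=0$, such that either $Q(V)<0$ or $V$ is constant.
\end{proposition}

\begin{proof}
Let $u$ be a harmonic function on $\Sigma$ with $\partial_\nu u=f$. If $\Sigma$ is flat, take $V=\nabla u$. Then $Q(V,N)=0$ and $Q(V)=-\int|\nabla^2u|^2$. So assume that $\Sigma$ is not flat.

Let $X$ be any smooth tangent field with $\dv X=\curl X=0$. By Lemma \ref{stable}(b) the problem
$$\Delta\varphi+|A|^2\varphi=0\ \text{ in }\Sigma,\qquad\partial_\nu\varphi=-\langle AX,\nu\rangle\ \text{ on }\partial\Sigma$$
has trivial kernel, hence a unique solution. Put $V_X=X+\varphi N$; it depends linearly on $X$. Let $B,Y$ be given by \eqref{BY}. Then $B$ is symmetric and trace free, so
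\begin{equation}\label{YB}
Q(V_X)=\int_\Sigma|Y|^2-|B|^2.
\end{equation}
We have $\langle Y,\nu\rangle=0$ on $\partial\Sigma$. In an oriented orthonormal frame the Codazzi equations give
$$\dv Y=\Delta\varphi+\langle A,\nabla X\rangle=\langle A,B\rangle,\qquad\curl Y=\langle ABe_1,e_2\rangle-\langle ABe_2,e_1\rangle.$$
In particular $Q(V_X,N)=\int\langle A,B\rangle=\int\dv Y=0$. Choose the frame so that
$$A=\begin{pmatrix}\lambda&0\\0&-\lambda\end{pmatrix},\qquad B=\begin{pmatrix}a&b\\b&-a\end{pmatrix}.$$
Then $\dv Y=2\lambda a$ and $\curl Y=-2\lambda b$. Hence
\begin{equation}\label{point}
(\dv Y)^2+(\curl Y)^2=|A|^2|B|^2.
\end{equation}

Let $\mathcal H$ be the space of tangent fields which are free of divergence and curl and are tangent to $\partial\Sigma$. It has finite dimension, being isomorphic to $H^1(\Sigma;\R)$. With $J$ denoting rotation by $90^\circ$, the Hodge decomposition of $Y$ reads
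$$Y=\nabla\alpha+J\nabla\psi+\Theta(X),\qquad\Theta(X)\in\mathcal H,$$
where $\Delta\alpha=\dv Y$, $\partial_\nu\alpha=0$, and $\Delta\psi=\curl Y$, $\psi|_{\partial\Sigma}=0$. The three terms are $L^2$-orthogonal. We add a constant to $\alpha$ to make it balanced.

\begin{lemma}\label{hodge}
If $\Theta(X)=0$, then either $Q(V_X)<0$ or $V_X$ is constant.
\end{lemma}

\begin{proof}
If $Y\equiv0$, this is clear from \eqref{YB}. Otherwise Lemma \ref{stable}(b),(c) gives
$$\int_\Sigma|A|^2(\alpha^2+\psi^2)<\int_\Sigma|\nabla\alpha|^2+|\nabla\psi|^2=\int_\Sigma|Y|^2.$$
On the other hand, by \eqref{point},
$$\int_\Sigma|Y|^2=-\int_\Sigma(\alpha\dv Y+\psi\curl Y)\le\Big(\int_\Sigma|A|^2(\alpha^2+\psi^2)\Big)^{1/2}\Big(\int_\Sigma|B|^2\Big)^{1/2}.$$
Therefore $\int|Y|^2<\int|B|^2$.
\end{proof}

We claim that the linear map $\Theta:\mathcal H\to\mathcal H$ is injective. Let $X\in\mathcal H$ and $\Theta(X)=0$. Then $Q(V_X)\le0$ by Lemma \ref{hodge}, while $\langle V_X,\nu\rangle=0$ and $Q(V_X,N)=0$. By Lemma \ref{stable}(a), $X$ vanishes on $\partial\Sigma$. Since $X$ is dual to the real part of a holomorphic $1$-form, $X\equiv0$.

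So $\Theta$ maps $\mathcal H$ onto itself, and there is $X_0\in\mathcal H$ with $\Theta(\nabla u+X_0)=0$. The field $V=V_{\nabla u+X_0}$ has the required properties.
\end{proof}

\begin{corollary}\label{local}
Let $c=\frac1{2|\Sigma|}\int_{\partial\Sigma}g(\nu)$. There is $\kappa\ge0$ such that
$$W(K_t)^{1/2}\le(1+ct)\,W(K)^{1/2}-\kappa t^2+O(|t|^3).$$
One can take $\kappa>0$ unless $Dg(\nu)-cx$ is constant on $\partial\Sigma$.
\end{corollary}

\begin{proof}
By \eqref{flux}, $f=g(\nu)-c\langle x,\nu\rangle$ has integral zero. Let $V_0$ be the field given by Proposition \ref{key}, and apply Proposition \ref{barrier} to $V=cx+V_0$. By \eqref{special}, $Q(x)=2|\Sigma|$ and $Q(x,V_0+\sigma N)=\int_{\partial\Sigma}f=0$. Hence $M=2c^2|\Sigma|-\kappa'$, where
$$\kappa'=-Q(V_0)+\min_\sigma\Big\{\sigma^2\int_\Sigma|A|^2+\int_{\partial\Sigma}\II(V+\sigma N-\xi,V+\sigma N-\xi)\Big\}\ge0.$$
Thus $W(K_t)\le(1+ct)^2W(K)-\frac12\kappa't^2+O(|t|^3)$, and we take square roots. If $\kappa'=0$, then $V_0$ is constant, and for the minimizing $\sigma$ either $\sigma=0$ or $N$ is constant. Moreover $\xi-cx=V_0+\sigma N$ on $\partial\Sigma$. So $\xi-cx$ is constant.
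\end{proof}

\section{Brunn--Minkowski inequality}
The least area surface may jump as the body moves, so $W$ need not be differentiable. This causes no trouble, because Corollary \ref{local} provides a barrier on the correct side.

\begin{lemma}\label{concave}
Let $w$ be continuous on $[0,1]$. Suppose that for each $t_0\in(0,1)$ there is $c\in\R$ with $w(t_0+t)\le w(t_0)+ct+o(t^2)$ as $t\to0$. Then $w$ is concave.
\end{lemma}

\begin{proof}
Suppose $w$ goes below its chord $l$ on an interval $[a,b]$. For small $\varepsilon>0$ the function $w-l+\varepsilon(t-a)(b-t)$ has a negative minimum on $[a,b]$, attained at some $t_0\in(a,b)$. There $w(t_0+t)+w(t_0-t)-2w(t_0)\ge2\varepsilon t^2$, against the hypothesis.
\end{proof}

Two surfaces will be called {\it homothetic} if one is the image of the other under $x\mapsto\lambda x+a$ with $\lambda>0$.

\begin{theorem}\label{main}
For all convex bodies $K,L\subset\R^3$,
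$$W(K+L)^{1/2}\ge W(K)^{1/2}+W(L)^{1/2}.$$
If $K$ and $L$ are regular, equality holds if and only if some least area surface of $K$ is homothetic to a least area surface of $L$.
\end{theorem}

\begin{theorem}\label{mink}
Let $\Sigma$ be a least area surface of a regular body $K\subset\R^3$. Then for every convex body $L$,
\begin{equation}\label{M2}
\int_{\partial\Sigma}h_L(\nu)\ge2\sqrt{W(L)\,|\Sigma|}.
\end{equation}
If $L$ is regular, equality holds if and only if $\Sigma$ is homothetic to a least area surface of $L$. Moreover, every convex body $L$ satisfies
\begin{equation}\label{dual}
W(L)=\inf_\Sigma\frac1{4|\Sigma|}\Big(\int_{\partial\Sigma}h_L(\nu)\Big)^2,
\end{equation}
the infimum being taken over the least area surfaces of all regular bodies.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mink}]
By continuity it is enough to prove the two inequalities for regular $K$ and $L$. Then the bodies $(1-t)K+tL$ are regular. Apply Corollary \ref{local} to each of them with $g=h_L-h_K$. By Lemma \ref{concave}, $t\mapsto W((1-t)K+tL)^{1/2}$ is concave. At $t=1/2$ this is the inequality of Theorem \ref{main}.

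Next take $g=h_L$ in Corollary \ref{local}. For small $t>0$,
$$W(K)^{1/2}+tW(L)^{1/2}\le W(K+tL)^{1/2}\le(1+ct)W(K)^{1/2}-\kappa t^2+O(t^3).$$
So $cW(K)^{1/2}\ge W(L)^{1/2}$, which is \eqref{M2}. If equality holds, then $c>0$ and $\kappa=0$. Hence $Dh_L(\nu)=cx+a$ on $\partial\Sigma$ for a constant vector $a$. This says that $c\Sigma+a$ has its boundary on $\partial L$, with conormal equal to the normal of $\partial L$. By the maximum principle its interior lies in $\intr L$. Thus it is a free boundary minimal surface in $L$, of area $c^2W(K)=W(L)$. Conversely, if $\lambda\Sigma+a$ is a least area surface of $L$, then $h_L(\nu)=\langle\lambda x+a,\nu\rangle$ on $\partial\Sigma$, and \eqref{flux} gives equality in \eqref{M2}.

To prove \eqref{dual}, take regular bodies $L_j\supset L$ converging to $L$, with least area surfaces $\Sigma_j$. Since $h_L\le h_{L_j}$, the quotient in \eqref{dual} is at most $W(L_j)$ for $\Sigma_j$. Together with \eqref{M2} this gives \eqref{dual}.

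It remains to discuss equality in Theorem \ref{main}. Let $\Sigma$ be a least area surface of $K+L$. By \eqref{flux} and \eqref{M2},
$$2|\Sigma|=\int_{\partial\Sigma}h_K(\nu)+\int_{\partial\Sigma}h_L(\nu)\ge2|\Sigma|^{1/2}\big(W(K)^{1/2}+W(L)^{1/2}\big).$$
If equality holds, then $\Sigma$ is homothetic to a least area surface of $K$ and to one of $L$. Conversely, let $\Sigma_0$ and $\lambda\Sigma_0+a$ be least area surfaces of $K$ and $L$. Then $(1+\lambda)\Sigma_0+a$ is a free boundary minimal surface in $K+L$. Hence $W(K+L)\le(1+\lambda)^2W(K)$, and equality follows.
\end{proof}

Minkowski showed that a convex polyhedron is determined by the normals and the areas of its faces. Here is the corresponding fact for minimal surfaces. Let $\mu_\Sigma$ be the measure on $\mathbb S^2$ which is the image under $\nu$ of the arc length of $\partial\Sigma$.

\begin{corollary}\label{unique}
Let $\Sigma_0,\Sigma_1$ be least area surfaces of regular bodies $K_0,K_1$. If $\mu_{\Sigma_0}=\mu_{\Sigma_1}$, then $\Sigma_1$ is a translate of $\Sigma_0$.
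\end{corollary}

\begin{proof}
Call the common measure $\mu$. By \eqref{flux} and \eqref{M2}, $2|\Sigma_1|=\int h_{K_1}d\mu\ge2\sqrt{|\Sigma_0||\Sigma_1|}$, and likewise with the indices exchanged. So $|\Sigma_0|=|\Sigma_1|$ and equality holds in \eqref{M2}. Hence a translate of $\Sigma_0$ is a least area surface of $K_1$. This translate and $\Sigma_1$ have the same boundary $Dh_{K_1}({\rm spt}\,\mu)$ and the same conormal, so they coincide by unique continuation.
\end{proof}

\begin{remark}
(a) Equality in Theorem \ref{main} does not force the bodies to be homothetic. The unit ball $\mathbb B$ has width $\pi$ by the area bound of \cite{FS}. If a regular body $L$ contains $\mathbb B$ and lies in a cylinder circumscribed about $\mathbb B$, then an equatorial disk is a least area surface of both.

(b) Theorem \ref{main} bounds the areas of all free boundary minimal surfaces from below. For instance, if $K$ is regular, each one in $K+r\mathbb B$ has area at least $(W(K)^{1/2}+r\sqrt\pi)^2$.

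(c) If $\Sigma$ is simply connected, the boundary of its conjugate surface $\Sigma^*$ is a closed curve with unit tangent $\nu$, for a suitable orientation. The left side of \eqref{M2} is the length of this curve measured by $h_L$. So \eqref{dual} presents the least area problem as an isoperimetric problem for the conjugate contours.
\end{remark}

\section{Symmetric bodies}
The identity \eqref{point} is special to surfaces. For centrally symmetric bodies, however, there is a natural minimization problem which we can treat in every dimension, because the required test functions are odd.

\begin{definition}
Let $K=-K$ be a convex body in $\R^{n+1}$. A measurable set $E\subset K$ is a {\it half} of $K$ if $-E=K\setminus E$ up to a null set. Define
$$I(K)=\inf\{{\rm Per}(E;\intr K):E\text{ is a half of }K\}.$$
\end{definition}

The infimum is attained by compactness in $BV$, and it is positive. Being monotone and homogeneous of degree $n$, $I$ is continuous. Note that a central hyperplane section of a regular body can be a minimizer only if it is orthogonal to $\partial K$.

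\begin{theorem}\label{sym}
Let $n\ge1$. For all convex bodies $K=-K$ and $L=-L$ in $\R^{n+1}$,
$$I(K+L)^{1/n}\ge I(K)^{1/n}+I(L)^{1/n}.$$
\end{theorem}

\begin{proof}
Assume first that $n\ge5$. Let $K$ be regular and symmetric, and let $g$ be even. By continuity and Lemma \ref{concave} it suffices to find $c$ such that
\begin{equation}\label{goal}
I(K_t)\le(1+ct)^nI(K)+o(t^2).
\end{equation}

Let $E$ be a minimizing half and let $\Sigma$ be the closure of the part of its reduced boundary in $\intr K$. A change of $E$ in a ball $B_r(p)$ with $r<|p|$ can be matched by the opposite change in $B_r(-p)$. So $E$ minimizes the relative perimeter locally away from $0$. We use the interior regularity theory \cite{Si} and Gr\"uter's boundary regularity theorem \cite{Gr}. They give a compact symmetric set $S\ni0$, of Hausdorff dimension at most $\max(n-7,0)$, such that $\Sigma^\circ=\Sigma\setminus S$ is a smooth minimal hypersurface meeting $\partial K$ orthogonally along its boundary. Thus $\mathcal H^{n-4}(S)=0$ and $|\Sigma|=I(K)$. The outward normal $N$ of $E$ is an even function on $\Sigma^\circ$. We also have
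\begin{equation}\label{growth}
|\Sigma\cap B_r(p)|\le Cr^n\qquad\text{for all }p,r.
\end{equation}
To see this for $r<|p|$, remove $B_r(p)$ from $E$ and add $B_r(-p)\cap K$. For $r\ge|p|$, replace $E$ inside $B_{2r}(0)$ by a half space.

Below, $C_c^\infty(\Sigma^\circ)$ consists of the smooth functions which vanish near $S$; they need not vanish on $\partial K$. The next lemma is a version of a construction of Harvey and Polking \cite{HP}.

\begin{lemma}\label{cutoff}
There are smooth even functions $\eta_k:K\to[0,1]$ which vanish near $S$, equal $1$ outside the $1/k$-neighborhood of $S$, and satisfy
$$\partial_\nu\eta_k=0\ \text{ on }\partial K,\qquad\int_\Sigma|D\eta_k|^4+|D^2\eta_k|^2\to0.$$
\end{lemma}

\begin{proof}
Cover $S$ by a finite symmetric family of open balls whose radii $r_i$ are small powers of $2$, with $\sum r_i^{n-4}$ small. For each radius $r$ which occurs, take an even $\zeta_r:K\to[0,1]$ which vanishes on the balls of radius $r$ in the family and equals $1$ outside the concentric balls of radius $4r$, with $|D^m\zeta_r|\le Cr^{-m}$ for $m=1,2$ and $\partial_\nu\zeta_r=0$. It is obtained by mollifying a characteristic function and composing with a map which moves points by at most $r$ and is constant along the normals of $\partial K$ in a collar of width comparable to $r$. Put $\eta=\prod_r\zeta_r$. Consider a point lying in some enlarged ball, and let $4r$ be the least radius of such a ball. Summing geometric series gives $|D\eta|\le C/r$ and $|D^2\eta|\le C/r^2$ at this point. By \eqref{growth} the integral is at most $C\sum r_i^{n-4}$.
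\end{proof}

\begin{lemma}\label{dense}
The functions $\Delta v$, where $v\in C_c^\infty(\Sigma^\circ)$ is even and $\partial_\nu v=0$, are dense among the even functions in $L^2(\Sigma)$ with integral zero.
\end{lemma}

\begin{proof}
Let $\rho\in L^2(\Sigma)$ be even and orthogonal to all these functions. We must show that $\rho$ is constant. By parity it is also orthogonal to $\Delta v$ for odd $v$. So by elliptic regularity $\rho$ is smooth on $\Sigma^\circ$, with $\Delta\rho=0$ and $\partial_\nu\rho=0$. Put $F=\sqrt{1+\rho^2}\in L^2$. Since $\Sigma^\circ$ is minimal, $|\Delta\eta_k|\le C|D^2\eta_k|$. Hence
$$\int_\Sigma\eta_k\frac{|\nabla\rho|^2}{F^3}=\int_\Sigma\eta_k\Delta F=\int_\Sigma F\Delta\eta_k\to0,$$
and $\rho$ is locally constant.

For $\tau\in\R$ let $\Sigma'=\{\rho>\tau\}$ and $\Sigma''=\{\rho\le\tau\}$. These are symmetric unions of components of $\Sigma^\circ$. Oriented by $N$, each is an integer multiplicity current with no boundary in $\intr K$, by Stokes' theorem and $\int_\Sigma|D\eta_k|\to0$. So there are integer valued $BV$ functions $w',w''$ on $\intr K$ with $w'+w''=1_E$, whose derivatives are the measures $-N\,d\mathcal H^n$ on $\Sigma'$ and on $\Sigma''$ (see \cite[\S27]{Si}). As $N$ is even, $w'(x)+w'(-x)$ and $w''(x)+w''(-x)$ are constant integers $k',k''$, and $k'+k''=1$. One of them is odd, say $k'$. Then $\{w'>k'/2\}$ is a half of $K$, and its perimeter is at most $|\Sigma'|$ by the coarea formula. Minimality forces $|\Sigma''|=0$. Since $\tau$ is arbitrary, $\rho$ is constant.
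\end{proof}

Let $V$ be a smooth odd field on $K$ with $\langle V,\nu\rangle=g(\nu)$ on $\partial K$. For small $|t|$ the map $\Id+tV$ is an odd embedding of $K$. It sends each point of $\partial K$ into a supporting hyperplane of $K_t$, so its image contains $K_t$. The image of $E$, intersected with $K_t$, is therefore a half of $K_t$. By \eqref{area},
\begin{equation}\label{barrier2}
I(K_t)\le|\Sigma|+t\int_\Sigma\dv_\Sigma V+\frac{t^2}2Q(V)+O(|t|^3).
\end{equation}
With $g=0$ this shows that $\int\dv_\Sigma V=0$ and $Q(V)\ge0$ for odd fields tangent to $\partial K$. Any smooth odd field along $\Sigma^\circ$, which vanishes near $S$ and is tangent to $\partial K$ on the boundary, extends to such a field. Hence $q(\varphi)\ge0$ for odd $\varphi\in C_c^\infty(\Sigma^\circ)$. Applying this to $\eta_k\varphi$, we get
\begin{equation}\label{odd}
\int_\Sigma|A|^2\varphi^2\le\int_\Sigma|\nabla\varphi|^2
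\end{equation}
for every smooth bounded odd $\varphi$ on $\Sigma^\circ$ with $\nabla\varphi\in L^2$. The functions $x_a/|x|$ qualify by \eqref{growth}, and their squares add up to $1$. So $A\in L^2(\Sigma)$.

Let $X$ be a smooth bounded odd tangent field on $\Sigma^\circ$ with $\nabla X\in L^2$. The components $N_aX_b-N_bX_a$ of $N\wedge X$ are odd. We have $|N\wedge X|=|X|$ and
$$|d(N\wedge X)|^2=\sum_i|N\wedge\nabla_{e_i}X-Ae_i\wedge X|^2=|\nabla X|^2+|A|^2|X|^2-|AX|^2.$$
Adding up \eqref{odd} over these components gives
\begin{equation}\label{ric}
\int_\Sigma|AX|^2\le\int_\Sigma|\nabla X|^2.
\end{equation}

We can now choose $V$. The number $\int\dv_\Sigma V$ in \eqref{barrier2} depends only on $g$; call it $nc|\Sigma|$. Take a smooth even function $u_0$ on $K$ with $\partial_\nu u_0=g(\nu)-c\langle x,\nu\rangle$ on $\partial K$. The field $cx+Du_0$ is admissible in \eqref{barrier2}, so $\Delta u_0=\dv_\Sigma Du_0$ has integral zero over $\Sigma$. Given $\varepsilon>0$, Lemma \ref{dense} provides $v$ such that $u=u_0+v$ satisfies $\int(\Delta u)^2<\varepsilon$; also $\int\Delta u=0$. The field $X=\nabla u$ is odd and bounded, and $|\nabla X|\le C(1+|A|)\in L^2$. By \eqref{special} and \eqref{ric},
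\begin{align*}
Q(cx+X)&=n(n-1)c^2|\Sigma|+\int_\Sigma|AX|^2+(\Delta u)^2-|\nabla X|^2\\
&<n(n-1)c^2|\Sigma|+\varepsilon.
\end{align*}
The fields
$$V_k=cx+Du_0+\big(\nabla v-\eta_k\langle Du_0,N\rangle N\big)$$
extend to fields admissible in \eqref{barrier2}, since the term in parentheses is odd, vanishes near $S$, and is tangent to $\partial K$. On $\Sigma^\circ$ we have $V_k-(cx+X)=(1-\eta_k)\langle Du_0,N\rangle N$. The differential of this is bounded by $C|D\eta_k|+C(1-\eta_k)(1+|A|)$, which tends to $0$ in $L^2$. Hence $Q(V_k)<n(n-1)c^2|\Sigma|+\varepsilon$ for large $k$. As $\varepsilon$ is arbitrary, \eqref{barrier2} yields \eqref{goal}. This proves the theorem for $n\ge5$.

Finally let $n\le4$ and $C=[-1,1]^4$. We claim that $I(K\times\varepsilon C)/|\varepsilon C|\to I(K)$ as $\varepsilon\to0$. Product halves give the upper bound. For the lower bound, rescale the minimizing halves to subsets of $K\times C$. Their total variation in the directions of $K$ is at most $\varepsilon^{-4}I(K\times\varepsilon C)\le|C|I(K)$, and in the directions of $C$ it is $O(\varepsilon)$. So they subconverge in $L^1$ to a set $E\times C$, where $E$ is a half of $K$. Lower semicontinuity proves the claim. Now put $a=I(K)^{1/n}$ and $b=I(L)^{1/n}$. Apply the case already proved to $K\times\varepsilon aC$ and $L\times\varepsilon bC$, and let $\varepsilon\to0$. The result is
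$$\big((a+b)^4I(K+L)\big)^{1/(n+4)}\ge a+b,$$
that is, $I(K+L)\ge(a+b)^n$.
\end{proof}

\section{Polyhedra}
We return to the relation between the lengths $\ell_i$ and the support numbers $h_i$ in \eqref{balance}. Fix unit vectors $\nu_1,\dots,\nu_m$ which positively span $\R^3$, and put $P(h)=\{x:\langle x,\nu_i\rangle\le h_i\}$. The vectors $h\in\R^m$ for which $P(h)$ has interior points form an open convex cone $\mathcal U$. The width of $P(h)$ is the limit of the least areas of any regular bodies converging to it.

\begin{corollary}\label{poly}
{\rm(a)} $W(P(h))^{1/2}$ is a concave function of $h\in\mathcal U$.

{\rm(b)} For each $h\in\mathcal U$ there are numbers $\ell_i\ge0$ such that
$$\sum\ell_i\nu_i=0,\qquad\sum\ell_ih_i=2W(P(h)),\qquad\sum\ell_ih_L(\nu_i)\ge2\sqrt{W(P(h))W(L)}$$
for every convex body $L$.

{\rm(c)} For almost every $h$ these numbers are unique, and $\ell_i=\partial W(P(h))/\partial h_i$.
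\end{corollary}

\begin{proof}
(a) follows from Theorem \ref{main}, since $P(h)+P(h')\subset P(h+h')$.

(b) Take regular bodies converging to $P=P(h)$, with least area surfaces $\Sigma_j$. The measures $\mu_{\Sigma_j}$ have bounded mass by \eqref{flux}, so they subconverge to a measure $\mu$. By \eqref{flux} and \eqref{M2},
$$\int e\,d\mu(e)=0,\qquad\int h_P\,d\mu=2W(P),\qquad\int h_L\,d\mu\ge2\sqrt{W(P)W(L)}.$$
Triangulating the normal cones of $P$, write each unit vector as $e=\sum\theta_i(e)\nu_i$, where the $\theta_i\ge0$ are bounded and measurable and $h_P(e)=\sum\theta_i(e)h_i$. Put $\ell_i=\int\theta_i\,d\mu$. Since $h_L(e)\le\sum\theta_i(e)h_L(\nu_i)$, these numbers have the stated properties.

(c) Let $w(h)=W(P(h))^{1/2}$. Taking $L=P(h')$ in (b) gives $\sum\ell_ih_i'\ge2w(h)w(h')$ for all $h'\in\mathcal U$, with equality at $h'=h$. So $\ell=2w\nabla w$ wherever the concave function $w$ is differentiable.
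\end{proof}

Thus the $\ell_i$ are limits of boundary lengths, the length along an edge being shared between the adjacent faces. For a tetrahedron they are proportional to the areas of the faces, and the vectors $\ell_i\nu_i$ are, up to scale, the sides of Smyth's quadrilateral. For a general polyhedron the balancing condition does not determine them, but the concave function $W^{1/2}$ does, for almost every $h$.

\begin{corollary}
Let $P_s$ be a Platonic solid of inradius $1$ with face normals $\nu_1,\dots,\nu_m$. Then every convex body $L\subset\R^3$ satisfies
$$W(L)\le\Big(\frac1m\sum_{i=1}^mh_L(\nu_i)\Big)^2W(P_s),$$
with equality for $L=P_s$.
\end{corollary}

\begin{proof}
We have $L\subset P(h)$ for $h_i=h_L(\nu_i)$. The symmetry group of $P_s$ permutes the $\nu_i$ transitively and preserves $W$. Average $h$ over this group and apply Corollary \ref{poly}(a).
\end{proof}

Several questions are left open by this work.\\

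\noindent{\bf Problems.}
\begin{enumerate}
\item Is $W^{1/n}$ concave under Minkowski addition on all convex bodies of $\R^{n+1}$ when $n\ge3$?
\item Does \eqref{M2} hold for every compact minimal surface in $\R^3$? It does when $L$ is a ball \cite{B} or an ellipsoid \cite{DYZ}, and by \eqref{dual} no larger constant is possible.
\item Is $W(K)=I(K)$ for every symmetric convex body $K\subset\R^3$?
\item For which tetrahedra is the width equal to the area of one of Smyth's disks?
\end{enumerate}

\end{document}
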